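\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\T{{\mathbf T}}
\def\S{{\mathbf S}}
\def\P{{\mathbf P}}
\def\E{{\mathbf E}}
\def\K{{\mathbf K}}
\def\cW{{\mathcal W}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\eps{\epsilon}
\def\th{\theta}
\def\La{\Lambda}
\def\de{\delta}

\begin{document}

\title[Collisions of $N$ Hard Spheres on the Torus]
{On the Distribution of Collisions for $N$ Hard Spheres on the Torus:\\
from the Periodic Lorentz Gas to Kac's Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $N$ hard spheres of diameter $r$ in $\R^d/\Z^d$, $d\ge2$, with
random initial data, on the time scale $r^{1-d}$. For $N=2$ this is the
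periodic Lorentz gas. We prove that, for every $N$, the sequence of
collisions converges in law as $r\to0^+$. In the limit each pair of balls
carries a random lattice, which is renewed whenever one of the two balls
collides. The limit is never Kac's process: given the velocities, the first
collision time has a tail of order $t^{-N(N-1)/2}$. For large $N$, however,
it is within $O(N^{-1/4})$ in total variation of Kac's process with a single
modification: the rate of immediate recollisions is divided by $\zeta(d)$.
We deduce the space homogeneous Boltzmann equation, for all times, in the
limit $r\to0^+$ followed by $N\to\infty$.
\end{abstract}

\maketitle

\section{Statement of the problem and main results}

\subsection{Hard spheres on the torus}

Let $d\ge2$, $N\ge2$ and $r\in(0,\frac12)$. Consider $N$ balls of diameter
$r$ and unit mass in $\T^d=\R^d/\Z^d$, with centers $q=(q_1,\dots,q_N)$ and
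velocities $v=(v_1,\dots,v_N)$. For each pair $p=(i,j)$ with $i<j$, set
$$
x_p=q_i-q_j\,,\qquad u_p=v_i-v_j\,,\qquad e_p=u_p/|u_p|\,.
$$
The balls move freely until $x_p=rn$ in $\T^d$ for some pair $p$ and some
unit vector $n$ with $u_p\cdot n<0$. Then $v$ is replaced by $v^n$, where
\begin{equation}\label{Coll}
v^n_i=v_i-(u_p\cdot n)n\,,\quad v^n_j=v_j+(u_p\cdot n)n\,,\quad
v_l^n=v_l\ \ (l\ne i,j)\,.
\end{equation}
The flow is defined almost everywhere and preserves $|v|$ and the measure
$dq\,dv$ \cite{Al}. Almost every trajectory has infinitely many collisions,
since a line of irrational direction is dense in $\T^d$.

Let the initial datum have a probability density $F$ on
$\T^{dN}\times\R^{dN}$, independent of $r$. Overlapping configurations have
vanishing probability as $r\to0^+$ and are discarded. The time between
collisions is of order
$$
R=r^{1-d}\,.
$$
Denote by $Rt^r_m$, $p^r_m$ and $n^r_m$ the time, the pair and the normal
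of the $m$-th collision, and set $V^r(t)=v(Rt)$.

\subsection{Two questions}

Kac \cite{Ka} proposed to describe a homogeneous dilute gas by the Markov
process on $\R^{dN}$ in which each pair $p$ undergoes the collision
(\ref{Coll}) at the rate
\begin{equation}\label{KacRate}
(u_p\cdot n)_-\,dn\,,\qquad\hbox{where }a_-=\max(-a,0)\,.
\end{equation}
As $N\to\infty$ this process leads to the Boltzmann equation \cite{Sz,No}.
Its randomness is postulated, and this raises two questions.
\begin{itemize}
\item[(Q1)] Does $V^r$ converge in law as $r\to0^+$?
\item[(Q2)] If so, how is the limit related to Kac's process?
\end{itemize}

For $N=2$, the relative position $x_p$ is a periodic Lorentz gas with
obstacles of radius $r$, and the answers are known. Bourgain, Golse and
Wennberg \cite{BGW} bounded the distribution of free path lengths, whose
$1/t$ tail rules out the linear Boltzmann equation \cite{Go}. Caglioti and
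Golse \cite{CG1} computed the constant in this tail for $d=2$, after a
Ces\`aro average in $r$. The limiting distribution was obtained by Boca and
Zaharescu \cite{BZ} for $d=2$, and by Marklof and Str\"ombergsson \cite{MS1}
for all $d$. The limiting process was found in \cite{CG2,MS2}. The general
theory of \cite{MS5} treats other configurations of fixed scatterers, again
with one moving particle.

At the other extreme, the theorem of Lanford \cite{La} and its long time
versions \cite{DHM1,DHM2,Hu} concern a number of balls comparable to $R$,
up to slowly varying factors. To our knowledge, (Q1) has not been answered
for any fixed $N\ge3$.

\subsection{The limit process}\label{LIMIT}

Let $X_0$ be the space of lattices of covolume $1$ in $\R^d$, and $X$ the
space of their translates. Both carry their Haar probability measure (see
the Appendix). When a pair $p$ is understood, we write
$y^\perp=y-(y\cdot e_p)e_p$.

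A \emph{clock} attached to the pair $p$ is a discrete set $\La\subset\R^d$,
which becomes $\La-tu_p$ after a time $t$. It \emph{rings} when one of its
points $y$ reaches the disk $\{y\cdot e_p=0,\ |y^\perp|<1\}$. The pair $p$
then collides with the normal
\begin{equation}\label{Normal}
n=-y^\perp-\sqrt{1-|y^\perp|^2}\;e_p\,.
\end{equation}
The data of the construction are
$$
Z=(v,(\La_p)_p)\in\R^{dN}\times X^{N(N-1)/2}\,,\qquad
W_1,W_2,\dots\in\cW:=X_0\times X^{2N-4}\,.
$$
At time $0$ the velocities are $v$, and the pair $p$ carries the clock
$\La_p$. Suppose that the $m$-th ring comes from the pair $p$, with normal
$n$, and write $W_m=(\La^0,\La^1,\dots,\La^{2N-4})$. Then
\begin{itemize}
\item the velocities are changed according to (\ref{Coll});
\item the pair $p$ receives the new clock $(\La^0\setminus\{0\})-n^\perp$,
where $\perp$ refers to the new direction $e_p$;
\item the $2N-4$ pairs which share exactly one ball with $p$ receive the new
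clocks $\La^1,\dots,\La^{2N-4}$, in lexicographic order;
\item all the other pairs keep their clocks.
\end{itemize}
We take all the lattices in $Z,W_1,W_2,\dots$ to be Haar distributed,
independent of each other and of $v$. This defines a random sequence of
times, pairs and normals $(t_m,p_m,n_m)_{m\ge1}$, and a piecewise constant
velocity process $V(t)$.

\subsection{Main results}

Our first theorem answers (Q1).

\begin{Thm}\label{MAIN}
Let $d\ge2$ and $N\ge2$, and let $F$ be a probability density on
$\T^{dN}\times\R^{dN}$. As $r\to0^+$,
$$
\big(v(0),(t^r_m,p^r_m,n^r_m)_{m\ge1}\big)\ \longrightarrow\
\big(v,(t_m,p_m,n_m)_{m\ge1}\big)\quad\hbox{in law,}
$$
where $v$ has density $\int F\,dq$. Moreover $t_m\to\infty$ almost surely,
and $V^r\to V$ in law in the Skorokhod space $D([0,\infty),\R^{dN})$.
\end{Thm}

Let $\Phi(\xi)$ be the probability that a random $\La\in X$ misses a given
cylinder of radius $1$ and length $\xi$. This is the limiting distribution
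of free path lengths for the periodic Lorentz gas, and
$\Phi(\xi)\sim c_d/\xi$ as $\xi\to\infty$ \cite{MS3}. One has
$c_2=1/\pi^2$, which is the constant $2/\pi^2$ of \cite{CG1} when obstacles
are measured by their diameter. The initial clocks being independent,
\begin{equation}\label{Tail}
\P(t_1>t\,|\,v)=\prod_p\Phi(|u_p|t)\sim
\Big(\frac{c_d}t\Big)^{N(N-1)/2}\prod_p\frac1{|u_p|}
\quad\hbox{as }t\to\infty\,.
\end{equation}
This law is not exponential, so that $V$ is not Kac's process for any $N$.

The situation changes as $N\to\infty$. Each ball then collides about once
in a time $1/N$. Call a pair \emph{linked} if the last collision of each of
its two balls was with the other one. For given initial velocities $v$ with
distinct components, consider three laws for the sequence of collisions on
the time interval $[0,T/N]$:
\begin{itemize}
\item $\P_v$, given by the limit process;
\item $\K_v$, given by Kac's rates (\ref{KacRate});
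\item $\K'_v$, given by the same rates, divided by $\zeta(d)$ for linked
pairs.
\end{itemize}
Let $H(\cdot|\cdot)$ denote the relative entropy. The next theorem answers
(Q2).

\begin{Thm}\label{KAC}
There is a constant $C$, depending only on $d$, such that, if
$|v|^2\le\cE N$ and $N\ge C\cE T^2$, then
$$
H(\P_v|\K'_v)\le\frac{CT^3\cE^{3/2}}{\sqrt N}\,,\qquad
H(\P_v|\K_v)\le CT\sqrt\cE+\frac{CT^3\cE^{3/2}}{\sqrt N}\,.
$$
\end{Thm}

By Pinsker's inequality, $\P_v$ and $\K'_v$ are at distance $O(N^{-1/4})$
in total variation. This bound covers the whole history of all $N$ balls.
The second bound shows that any sequence of events of vanishing probability
for Kac's process also has vanishing probability for the limit process.
Here is one consequence.

\begin{Cor}\label{BOLTZ}
Let $f_0$ be a probability density on $\T^d\times\R^d$ with a finite third
moment in velocity, and let $F=f_0^{\otimes N}$. Let $f$ be the energy
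conserving solution of
\begin{equation}\label{Boltz}
\partial_tf(w)=\iint\big(f(w')f(w'_*)-f(w)f(w_*)\big)
((w-w_*)\cdot n)_-\,dn\,dw_*
\end{equation}
with initial datum $\int f_0\,dx$, where $(w',w_*')$ is given by
(\ref{Coll}). Then, for all $t\ge0$, $\eps>0$ and $\phi\in C_b(\R^d)$,
$$
\lim_{N\to\infty}\limsup_{r\to0^+}\ \P\Big(\Big|\frac1N\sum_{i=1}^N
\phi\Big(v_i\Big(\frac{Rt}N\Big)\Big)-\int\phi(w)f(t,w)\,dw\Big|\ge\eps\Big)=0\,.
$$
\end{Cor}

There is no restriction here on the time, on the regularity of $f_0$ or on
its distance to equilibrium. The limitation is that $r$ must tend to $0$
before $N$ tends to infinity; our method gives no explicit joint regime.

Let us explain what is new in the proof. With one moving particle, each
collision provides a fresh random direction, which is used to equidistribute
the next lattice \cite{MS2}. For $N\ge3$ two difficulties appear. First,
one collision normal must equidistribute $2N-3$ lattices at once. We obtain
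this for typical incoming velocities from a variance computation and a
disjointness argument. Secondly, the normal of a collision is a function of
the past, and it must be varied without disturbing the other clocks or the
earlier collisions. We do this by solving a two point boundary value problem
for the whole trajectory. The convexity of wave fronts shows that its
solution stays close to the original trajectory at all earlier times.

Independent lattices and product formulas like (\ref{Tail}) occur in
\cite{MS4} for unions of incommensurable lattices of fixed scatterers. See
also \cite{LM} for loss of memory with polyhedral scatterers.

\section{Properties of the limit process}

Throughout this section the initial velocities are pairwise distinct. Let
$\ell_p(t)$ be $|u_p|$ times the age of the clock carried by $p$ at time
$t$.

\begin{Lem}\label{RATES}
Given $v$ and the collisions before time $t$, the pair $p$ collides with
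normal $n$ at a rate $h_p(t,n)(u_p\cdot n)_-\,dn$. There is $\ell_0>0$ such
that, if $\ell_p(t)\le\ell_0$,
\begin{equation}\label{Hazard}
h_p=\begin{cases}
1+O(\ell_p(t))&\hbox{if $p$ is not linked,}\\
\zeta(d)^{-1}+O(\ell_p(t))&\hbox{if $p$ is linked.}
\end{cases}
\end{equation}
The constants depend only on $d$. Moreover $t_m\to\infty$ almost surely.
\end{Lem}

\begin{proof}
Consider a new clock. By Kronecker's theorem it almost surely has points in
the half-cylinder $\{y\cdot e_p>0,\ |y^\perp|<1\}$. Let $y$ be the first
one, and set $\xi=y\cdot e_p$ and $b=-y^\perp$. Let $\omega$ be the volume
of the unit ball of $\R^{d-1}$. We estimate the density $\pi(\xi,b)$, using
the mean value formulas (A3) and (A4) of the Appendix.

Suppose that the clock is a random element of $X$. Its points have intensity
$1$, and so do its pairs of distinct points. Hence
$1-\omega\xi\le\pi(\xi,b)\le1$.

Suppose that the clock is $(\La^0\setminus\{0\})-s$, with $|s|<1$. We are
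looking for the first vector $z\in\La^0$ with $z\cdot e_p>0$ and
$|z^\perp-s|<1$. The disk $\{|z^\perp-s|<1\}$ is convex and contains $0$,
so that $z$ is primitive. Hence $\pi\le\zeta(d)^{-1}$. A primitive vector
$z$ in the cylinder can only be preceded by a vector $z'$ which is linearly
independent of $z$. For $d\ge3$, (A4) gives
$\pi\ge\zeta(d)^{-1}(1-\omega\xi)$. For $d=2$ one has
$1\le|\det(z,z')|\le4\xi$, so that $\pi=\zeta(2)^{-1}$ for $\xi<\frac14$.

A clock influences the process only when it rings, and it is then discarded.
Therefore, given the collisions before $t$, the clocks in use are
independent, and each of them is conditioned on $\xi>\ell_p(t)$. By
(\ref{Normal}), $b=n^\perp$ and $|u_p|\,db=(u_p\cdot n)_-\,dn$. Thus
$$
h_p(t,n)=\frac{\pi(\ell_p(t),n^\perp)}{\P(\xi>\ell_p(t))}\,,
$$
which implies (\ref{Hazard}).

Finally, consider a time interval of length $\ell_0/(2|v|)$. The clocks
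created in this interval ring in it at a bounded total rate. There are at
most $N(N-1)/2$ older clocks, and each of them rings at most once. Hence the
interval contains finitely many collisions.
\end{proof}

The first $k$ collisions are determined by
$$
Y_k=(Z,W_1,\dots,W_{k-1})\,.
$$
Call $Y_k$ \emph{regular} if the following conditions hold.
\begin{itemize}
\item The velocities are pairwise distinct before and after each of these
$k$ collisions.
\item For each $m\le k$, the duration $\tau=t_m-t_{m-1}$ is positive and
finite (with $t_0=0$). At time $t_{m-1}+0$, the closed cylinders
$\{0\le y\cdot e_p\le\tau|u_p|,\ |y^\perp|\le1\}$ of the various pairs
contain altogether exactly one point of the corresponding clocks, namely the
point which rings at time $t_m$.
\end{itemize}
Denote by $\cO_k$ the set of regular data.

\begin{Lem}\label{REG}
The set $\cO_k$ is open and has probability $1$. The collisions
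$(t_m,p_m,n_m)_{m\le k}$ are continuous functions on $\cO_k$.
\end{Lem}

\begin{proof}
Openness and continuity follow by induction on $k$, since a compact set
contains finitely many points of a clock.

A new clock almost surely has no point on the boundary of its half-cylinder,
and no two points with the same value of $y\cdot e_p$. Its ringing time has
a density, independently of the clocks created before it or with it. Thus no
two ringing times coincide. Each normal has a density, so that the outgoing
velocities are almost surely distinct.
\end{proof}

\section{The lattices attached to a trajectory}

For a unit vector $e$, define $D_r(e)\in SL_d(\R)$ by
$$
D_r(e)x=r^{d-1}(x\cdot e)e+r^{-1}\big(x-(x\cdot e)e\big)\,.
$$
This is the rescaling used in \cite{MS1}. Expanding $D_r(e')-D_r(e)$, one
finds that, if $|e'-e|\le\eps r^d$ with $\eps$ bounded,
\begin{equation}\label{Shear}
D_r(e')D_r(e)^{-1}=I-r^{-d}(e'-e)e^T+O(\eps r^d)\,.
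\end{equation}

To a state $(q,v)$ we attach the affine lattices
$$
\La^r_p=D_r(e_p)(\Z^d-x_p)\in X\,.
$$
Formula (\ref{Shear}) gives the following stability property.
\begin{itemize}
\item[(S)] If $x_p$ changes by $O(\eps r)$ and $e_p$ by $O(\eps r^d)$, then
$\La^r_p$ is moved by an affine map within $O(\eps)$ of the identity.
\end{itemize}

Let $Z^r=(v,(\La^r_p)_p)$ be computed at time $0$. A collision of $p=(i,j)$
is described by the positions $\hat q=(q_l)_{l\ne i}$, the incoming
velocities $v$ and the normal $n$. Define
$$
W^r_p(\hat q,v,n)\in\cW
$$
as follows. Its first component is $D_r(e_p)\Z^d$. Its other components are
the lattices $\La^r_{p'}$ of the pairs $p'$ sharing exactly one ball with
$p$. All of them are computed with $q_i=q_j+rn$ and with the velocities
$v^n$. This definition makes sense for either sign of $u_p\cdot n$.

Let $W^r_m$ be the value of this function at the $m$-th collision, and set
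$$
Y^r_k=(Z^r,W^r_1,\dots,W^r_{k-1})\,.
$$

\begin{Lem}\label{CODE}
Let $K\subset\cO_k$ be compact. There is $\kappa>0$ such that the following
holds for small $r$ whenever $Y^r_k\in K$.

The first $k$ collisions of the trajectory have the pairs and the normals
given by the construction of section \ref{LIMIT} applied to $Y^r_k$. Their
rescaled times agree with those of the construction up to $O(r^d)$. They
depend smoothly on the initial datum nearby. Moreover, for $m\le k$,
\begin{equation}\label{Margins}
t^r_m-t^r_{m-1}\ge\kappa\,,\quad t^r_k\le1/\kappa\,,\quad
|u_{p^r_m}\cdot n^r_m|\ge\kappa\,,
\end{equation}
and all relative speeds lie in $[\kappa,1/\kappa]$ before and after these
collisions.

Finally, the set of initial data $\{Y_k^r\in K\}$ is compact.
\end{Lem}

\begin{proof}
A free motion of duration $Rt$ replaces $\La^r_p$ by $\La^r_p-tu_p$. The
pair $p$ is in contact with normal $n$ exactly when $\La^r_p$ contains the
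point
$$
-D_r(e_p)(rn)=-n^\perp-r^d(n\cdot e_p)e_p\,.
$$
For an incoming contact, $n$ is therefore given exactly by (\ref{Normal}),
and the contact precedes the ring by a rescaled time $O(r^d)$.

Just after the collision, $\La^r_p$ is $D_r(e_p)\Z^d-n^\perp$, shifted by
$O(r^d)$ along $e_p$. The point coming from $0\in\Z^d$ is moving away from
the disk and can be deleted. The lattices of the pairs disjoint from $p$ are
not affected.

Thus the true dynamics differs from the construction only by shifts of size
$O(r^d)$ along the axes of the cylinders. On $K$, the strict inequalities
defining $\cO_k$ hold with a uniform margin. By induction on $m\le k$, these
shifts neither create a contact nor change the order of the collisions. All
these collisions are binary and transversal, whence the smoothness and the
bounds.

The same induction shows that $Y_1^r,\dots,Y_k^r$ are continuous at any
limit of points of $\{Y^r_k\in K\}$. Hence this bounded set is closed.
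\end{proof}

We also need the classical bound on the flux of collisions.

\begin{Lem}\label{FLUX}
Assume that $F$ is bounded and supported in $\{|v|\le A\}$. For each pair
$p$ and each measurable $g\ge0$,
$$
\E\sum g(\hat q,v,n)\le T\|F\|_{L^\infty}
\int_{|v|\le A}g(\hat q,v,n)(u_p\cdot n)_-\,d\hat q\,dv\,dn\,,
$$
where the sum runs over the collisions of $p$ before time $RT$.
\end{Lem}

\begin{proof}
By Liouville's theorem, the density remains bounded by $\|F\|_{L^\infty}$
and supported in $\{|v|\le A\}$. The volume which crosses the surface
$\{x_p=rn\}$ per unit time is at most
$r^{d-1}(u_p\cdot n)_-\,d\hat q\,dv\,dn$, and $Rr^{d-1}=1$.
\end{proof}

\section{An equidistribution theorem}

The next proposition turns the equidistribution of one lattice into the
joint equidistribution of several. Its proof rests on the disjointness of
the identity from every ergodic transformation, in the sense of Furstenberg
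\cite{Fu}.

\begin{Prop}\label{JOINT}
Let $\Omega$ be an open subset of a Euclidean space, and let
$e_1,\dots,e_M:\Omega\to\S^{d-1}$ be smooth. Assume that, at almost every
point, their differentials have rank $d-1$ and pairwise distinct kernels.
Let each of $x_1,\dots,x_M\in\R^d$ be either $0$ or outside $\Q^d$. Let
$\th\in\Omega$ be random with an absolutely continuous law. Then, as
$r\to0^+$,
$$
\big(\th,\ D_r(e_1(\th))(\Z^d-x_1),\dots,D_r(e_M(\th))(\Z^d-x_M)\big)
$$
converges in law to $(\th,\La_1,\dots,\La_M)$. Here the $\La_l$ are
independent of each other and of $\th$, and $\La_l$ is Haar distributed in
$X_0$ if $x_l=0$, and in $X$ otherwise.
\end{Prop}

\begin{proof}
The map $e_1$ sends absolutely continuous measures to absolutely continuous
measures. Hence the case $M=1$ follows from (A1), applied to the law of
$\th$ multiplied by an arbitrary nonnegative test function.

We argue by induction on $M$. The joint laws are tight. Let $\nu$ be a limit
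point, and let $\nu_\th$ be its conditional measures given $\th$. By the
induction hypothesis, for almost every $\th$, the measure $\nu_\th$ projects
to the Haar measure on the first factor, and to the product of Haar measures
on the other $M-1$ factors.

Fix a vector $a$. Replacing $\th$ by $\th+r^da$ changes its law by $o(1)$ in
total variation. By (\ref{Shear}), it multiplies the $l$-th lattice by
$U_l(\th,a)+o(1)$, where
$$
U_l(\th,a)=I-\big(De_l(\th)a\big)\,e_l(\th)^T\,.
$$
Hence $\nu_\th$ is invariant under $(U_1(\th,a),\dots,U_M(\th,a))$ for
almost every $\th$. Using a countable dense set of vectors $a$, we may
assume that this holds for all $a$ at once.

The kernels are distinct and have the same dimension. We can therefore
choose $a\in\ker De_1(\th)$ outside all the other kernels. Then $U_1=I$,
while $U_2,\dots,U_M$ are nontrivial unipotent matrices. By (A2) they are
mixing, so that $U=(U_2,\dots,U_M)$ is ergodic for the product of Haar
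measures. For bounded functions $f$ of $\La_1$ and $g$ of
$(\La_2,\dots,\La_M)$, invariance and the mean ergodic theorem give
$$
\int fg\,d\nu_\th=\int f\cdot\frac1L\sum_{j=1}^Lg\circ U^j\,d\nu_\th
\ \underset{L\to\infty}\longrightarrow\ \int f\,d\nu_\th\int g\,d\nu_\th\,.
$$
Thus $\nu_\th$ is the product of the Haar measures.
\end{proof}

Of course $\Omega$ can also be an open subset of a manifold, by a partition
of unity.

\begin{Cor}\label{INIT}
As $r\to0^+$, $Z^r$ converges in law to $Z$.
\end{Cor}

\begin{proof}
For almost every $q$, no $x_p$ is rational. Condition on $q$, and apply
Proposition \ref{JOINT} with $\th=v$ and the maps $e_p$. These have rank
$d-1$. If $p\ne p'$, pick a ball of $p'$ which is not in $p$, and vary its
velocity orthogonally to $e_{p'}$. This moves $e_{p'}$ and not $e_p$, so
that the kernels are distinct.
\end{proof}

For $f\in C_c(\cW)$, let $\langle f\rangle$ be its mean for the product of
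Haar measures.

\begin{Cor}\label{VAR}
For each pair $p$, each $f\in C_c(\cW)$, $\lambda\in L^\infty(\S^{d-1})$ and
$A>0$,
$$
\int_{|v|\le A}\Big|\int_{\S^{d-1}}\lambda(n)
\big(f(W^r_p(\hat q,v,n))-\langle f\rangle\big)\,dn\Big|^2\,d\hat q\,dv\to0
\quad\hbox{as }r\to0^+\,.
$$
\end{Cor}

\begin{proof}
Let $p=(i,j)$. By dominated convergence, we may fix $\hat q$ such that
$q_j-q_l$ is not rational for any $l\ne i,j$. Expand the square, and let
$\th=(v,n,n')$. It suffices to show that $W^r_p(\hat q,v,n)$ and
$W^r_p(\hat q,v,n')$ are asymptotically Haar distributed, independent of
each other and of $\th$.

The difference $q_i-q_j=rn$ translates some of the affine components of
$W^r_p(\hat q,v,n)$ by $\pm n^\perp+O(r^d)$. In the limit this translation
is a continuous function of $\th$, and it preserves the Haar measure of $X$.
We may therefore replace $q_i$ by $q_j$. It remains to check the assumptions
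of Proposition \ref{JOINT} for the $2(2N-3)$ maps $e_{p'}(v^n)$ and
$e_{p'}(v^{n'})$, where $p'$ meets $p$.

For fixed $n$, the map $v\mapsto v^n$ is a linear isometry. Hence, as in
Corollary \ref{INIT}, the maps $e_{p'}(v^n)$ have rank $d-1$ and pairwise
distinct kernels. The same is true of the maps $e_{p'}(v^{n'})$.

To compare a map of the first family with one of the second, vary $n'$
alone. The first map does not change. Meanwhile $v_i^{n'}$ and $v_j^{n'}$
describe, antipodally, the whole sphere with diameter $[v_i,v_j]$. For
almost every $v$, this sphere contains none of the other $v_l$. Then
$n'\mapsto e_{p'}(v^{n'})$ is analytic and not constant, so that its
differential is nonzero almost everywhere. The two kernels are therefore
distinct.
\end{proof}

\section{Rotating the normal of one collision}

We now vary the normal of the $k$-th collision, while keeping the data
$Y^r_k$ almost fixed.

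\begin{Prop}\label{ROT}
Let $K\subset\cO_k$ be compact. There is a compact set $K'\subset\cO_k$ such
that the following holds for all small $\eta$ and $r$, and each
antisymmetric $d\times d$ matrix $S$ with $\|S\|\le\eta$.

There is a diffeomorphism $T_S$ between two open sets of initial data, both
containing $\{Y^r_k\in K\}$ and contained in $\{Y^r_k\in K'\}$, with these
properties.
\begin{enumerate}
\item It fixes $q(0)$, moves $v(0)$ by $O(\eta r^d)$, and moves each lattice
in $Y^r_k$ by an affine map within $O(\eta)$ of the identity.
\item At the $k$-th collision it preserves the pair and $\hat q$, moves the
incoming velocities by $O(\eta r^d)$, and replaces the normal $n$ by $e^Sn$.
\item Its Jacobian is $1+O(\eta)$.
\end{enumerate}
The constants do not depend on $r$, $\eta$ or $S$.
\end{Prop}

\begin{proof}
Choose $K'\subset\cO_k$ compact with $K$ in its interior, and let $\kappa$
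be given by Lemma \ref{CODE} for $K'$. We fix $q(0)$ and vary $v(0)$.

\smallskip\noindent
\emph{The linearized flow.} The following computation is the usual one for
wave fronts in semi-dispersing billiards \cite{SC}. Let $(\de q,\de v)$ be
the variation of the trajectory at a fixed time. Consider a collision of
$(i,j)$, with normal $n$ and incoming relative velocity $u$. Set
$\de x=\de q_i^--\de q_j^-$. The collision time varies by
$-(n\cdot\de x)/(n\cdot u)$, and the normal by $\de n$, where
\begin{equation}\label{DefL}
r\,\de n=\de x-\frac{n\cdot\de x}{n\cdot u}\,u=:L\,\de q^-\,.
\end{equation}
The map $L:\R^{dN}\to n^\perp$ satisfies $LL^T\ge I$. Let $\Sigma$ be the
isometry $v\mapsto v^n$. Differentiating (\ref{Coll}) gives
\begin{equation}\label{Lin}
\de q^+=\Sigma\,\de q^-\,,\qquad
\de v^+=\Sigma\big(\de v^-+r^{-1}|u\cdot n|\,L^TL\,\de q^-\big)\,.
\end{equation}

Write $\de q=RP\,\de v$. Initially $P=0$, and a free motion of duration $Rt$
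adds $tI$ to $P$. Since $R/r=r^{-d}$, (\ref{Lin}) shows that a collision
replaces $P$ by
\begin{equation}\label{Riccati}
\begin{aligned}
&\Sigma\big(P^{-1}+r^{-d}|u\cdot n|L^TL\big)^{-1}\Sigma^T\\
&\qquad=\Sigma\Big(P-PL^T\Big(\frac{r^d}{|u\cdot n|}I+LPL^T\Big)^{-1}LP\Big)
\Sigma^T\,.
\end{aligned}
\end{equation}
Hence $P$ is symmetric and nonnegative. By (\ref{Margins}), its value $P_m$
just before the $m$-th collision satisfies
$\kappa I\le P_m\le\kappa^{-1}I$.

Since $\de q\cdot\de v\ge0$, the norm $|\de q|$ is nondecreasing in time. At
the end of each free flight, $|\de v|\le|\de q|/(\kappa R)$. Let $\de q_*$
be the value of $\de q$ just before the $k$-th collision. We conclude that,
at all earlier times,
\begin{equation}\label{Back}
|\de q|\le|\de q_*|\,,\qquad|\de v|\le\frac{|\de q_*|}{\kappa R}\,.
\end{equation}

\smallskip\noindent
\emph{The Jacobian.} By (\ref{Lin}), the linear map
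$\de v(0)\mapsto\de q_*$ has a determinant of modulus
\begin{equation}\label{Jac}
J=R^{dN}r^{-d(d-1)(k-1)}\det P_k\prod_{m<k}
\det\big(r^dI+|u\cdot n|\,LP_mL^T\big)\,.
\end{equation}
In the $m$-th factor, $u$, $n$ and $L$ refer to the $m$-th collision, and
the determinant is taken on $n^\perp$. Since $LP_mL^T\ge\kappa I$, the right
hand side of (\ref{Riccati}) and the determinants in (\ref{Jac}) remain
smooth and nondegenerate at $r=0$. Thus $\log J$ is the sum of a constant
and a function of the rescaled times, normals and velocities which is
Lipschitz uniformly in $r$.

The $k$-th collision is transversal. Hence the map
$\Psi:v(0)\mapsto(t^r_k,\hat q,n)$, which records this collision, is a local
diffeomorphism. Computing the flux through the contact surface, we find
\begin{equation}\label{Vol}
dv(0)=J^{-1}|u\cdot n|\,dt\,d\hat q\,dn\,.
\end{equation}

\smallskip\noindent
\emph{Construction of $T_S$.} Pull back by $\Psi$ the vector field
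$(\dot t,\dot{\hat q},\dot n)=(0,0,Sn)$. This gives a smooth vector field on
a neighborhood of $\{Y_k^r\in K'\}$, along which $q(0)$ is constant. For
this field, the only nonzero component of $\de q_*$ is $rSn$, so that
$|\de q_*|\le\eta r$. By (\ref{Back}), $|\de q|\le\eta r$ and
$|\de v|=O(\eta r^d)$ up to the $k$-th collision.

By (\ref{DefL}) and (\ref{Margins}), the earlier collision times (before
rescaling) and the positions at these collisions move at speed $O(\eta r)$,
and the normals at speed $O(\eta)$. The relative speeds are at least
$\kappa$. By (S), the lattices in $Y^r_k$ move at speed $O(\eta)$.

Choose an open set $K_1\supset K$ whose closure lies in the interior of
$K'$. For small $\eta$, an orbit starting in $\{Y^r_k\in K_1\}$ stays in the
compact set $\{Y^r_k\in K'\}$ for times in $[-1,1]$. Likewise, an orbit
starting in $\{Y^r_k\in K\}$ stays in $\{Y^r_k\in K_1\}$. Let $T_S$ be the
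time one map, restricted to $\{Y^r_k\in K_1\}$.

Properties (1) and (2) have just been proved. Rotations preserve $dn$, and
$J^{-1}|u\cdot n|$ changes by a factor $1+O(\eta)$ along the orbit. Hence
(3) follows from (\ref{Vol}).
\end{proof}

\section{Proof of Theorem \ref{MAIN}}

Both laws in the theorem depend on $F$ in a way that does not increase total
variation. We may therefore assume that $F$ is continuous and compactly
supported. We prove by induction on $k$ that
\begin{equation}\label{Ind}
Y^r_k\to Y_k\quad\hbox{in law as }r\to0^+\,.
\end{equation}
The case $k=1$ is Corollary \ref{INIT}. Assume (\ref{Ind}), fix
$G\in C_c(\cO_k)$ and $f\in C_c(\cW)$, and set
$$
I_r=\int F\,G(Y^r_k)\,f(W^r_k)\,dq\,dv\,.
$$

\subsection{Step 1: averaging over the normal}

Apply Proposition \ref{ROT} with $K=\operatorname{supp}G$, and make the
change of variables $T_S$ in $I_r$. Let $p$ and $(\hat q,v,n)$ describe the
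$k$-th collision of the unperturbed trajectory.

The function $W^r_k\circ T_S$ equals $W^r_p(\hat q,v',e^Sn)$, with
$|v'-v|=O(\eta r^d)$. For small $\eta$, the outgoing relative speeds are
bounded below. By (S), this differs from $W^r_p(\hat q,v,e^Sn)$ by affine
maps within $O(\eta)$ of the identity. Continuous functions with compact
support are uniformly continuous under such maps. Using also properties (1)
and (3), we obtain
$$
\Big|I_r-\int F\,G(Y^r_k)\,f\big(W^r_p(\hat q,v,e^Sn)\big)\Big|\le\eps(\eta)\,,
$$
where the integral is over the initial data. Here $\eps(\eta)$ does not
depend on $S$ or on small $r$, and $\eps(\eta)\to0$ as $\eta\to0$.

Now let $e^S$ be random, uniformly distributed for the Haar measure of
$SO(d)$ on the set $\{e^S\,:\,\|S\|\le\eta\}$. Then $e^Sn$ has a probability
density $\lambda_n$ on $\S^{d-1}$, bounded uniformly in $n$. Set
$$
\Delta^r_p(\hat q,v,n)=\Big|\int\lambda_n(n')
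\big(f(W^r_p(\hat q,v,n'))-\langle f\rangle\big)\,dn'\Big|\,.
$$
Averaging the previous inequality gives
\begin{equation}\label{Step1}
\Big|I_r-\langle f\rangle\int F\,G(Y^r_k)\Big|
\le\eps(\eta)+\int F\,|G(Y^r_k)|\,\Delta^r_p(\hat q,v,n)\,.
\end{equation}

\subsection{Step 2: applying the equidistribution theorem}

On the support of $G$, the $k$-th collision occurs before time $R/\kappa$.
By Lemma \ref{FLUX}, the last term of (\ref{Step1}) is at most
$$
C\sum_p\int_{|v|\le A}\Delta^r_p(\hat q,v,n)\,d\hat q\,dv\,dn\,,
$$
with $C$ and $A$ independent of $r$. For each fixed $n$, the integral in
$(\hat q,v)$ tends to $0$ by Corollary \ref{VAR}. So does the whole
expression, by dominated convergence.

Let $r\to0^+$ and then $\eta\to0$ in (\ref{Step1}). By (\ref{Ind}),
$$
I_r\to\langle f\rangle\,\E\,G(Y_k)\,.
$$
Thus the law of $Y^r_{k+1}=(Y^r_k,W^r_k)$ converges vaguely on
$\cO_k\times\cW$ to the law of $Y_{k+1}$. The latter gives mass $1$ to this
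open set, by Lemma \ref{REG}. Hence the convergence is weak, and
(\ref{Ind}) holds for all $k$.

\subsection{Step 3: end of the proof}

By (\ref{Ind}) and Lemma \ref{REG}, for small $r$ the variable $Y^r_k$ lies
in a fixed compact subset of $\cO_k$ with probability as close to $1$ as we
wish. On this event, Lemma \ref{CODE} expresses the first $k$ collisions as
a continuous function of $Y^r_k$, up to an error $O(r^d)$. This proves the
convergence of the sequence of collisions.

The limiting times $t_m$ are strictly increasing, and they tend to infinity
by Lemma \ref{RATES}. On such sequences, the velocity path is a continuous
function of the initial velocities and the collisions, for the Skorokhod
topology. Hence $V^r\to V$ in law. \qed

\section{Applications to kinetic theory}

\begin{proof}[Proof of Theorem \ref{KAC}]
Conservation of energy gives, at all times,
\begin{equation}\label{Energy}
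|u_p|\le\sqrt{2\cE N}\,,\qquad\sum_p|u_p|^2\le N|v|^2\le\cE N^2\,.
\end{equation}
On $[0,T/N]$ one has $\ell_p\le|u_p|T/N\le T\sqrt{2\cE/N}$. If the constant
$C$ of the statement is large enough, Lemma \ref{RATES} therefore applies to
all pairs, and $h_p$ is bounded above and below by positive constants.

Consider a reference law with rates $g_p(u_p\cdot n)_-\,dn$. The likelihood
formula for marked point processes \cite{Ja} shows that the relative entropy
of $\P_v$ with respect to this law is
$$
\E\int_0^{T/N}\sum_p\int\Big(h_p\ln\frac{h_p}{g_p}-h_p+g_p\Big)
(u_p\cdot n)_-\,dn\,dt\,.
$$
For $g_p\in\{1,\zeta(d)^{-1}\}$, the expression in parentheses is
$O((h_p-g_p)^2)$.

For $\K'_v$, (\ref{Hazard}) gives $h_p-g_p=O(|u_p|T/N)$ for every pair. By
(\ref{Energy}),
$$
H(\P_v|\K'_v)\le C\,\frac{T^3}{N^3}\,\sup_t\sum_p|u_p|^3
\le\frac{C'T^3\cE^{3/2}}{\sqrt N}\,,
$$
where the supremum is also taken over all trajectories.

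For $\K_v$, the same bound holds for the pairs which are not linked. The
linked pairs are disjoint. The sum of their relative speeds is thus at most
$\sum_i|v_i|\le N\sqrt\cE$, and they contribute $O(T\sqrt\cE)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BOLTZ}]
Let $A_N$ be the event that
$$
\Big|\frac1N\sum_{i=1}^N\phi\big(V_i(t/N)\big)-\int\phi(w)f(t,w)\,dw\Big|
\ge\eps\,.
$$
The limit process almost surely has no collision at the fixed time $t/N$.
By Theorem \ref{MAIN}, the upper limit as $r\to0^+$ in the statement is at
most $\E\,\P_v(A_N)$, where $v$ has independent components with density
$\int f_0\,dx$.

Propagation of chaos for Kac's hard sphere process \cite{Sz,No} states that,
for such initial data with a finite third moment, the empirical measure at
time $t/N$ converges weakly in probability to the solution $f(t)$ of
(\ref{Boltz}). Hence $\K_v(A_N)\to0$ in probability.

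Fix $\cE>\iint|w|^2f_0\,dx\,dw$. Then $|v|^2\le\cE N$ with probability
tending to $1$. On this event, $H(\P_v|\K_v)$ is bounded uniformly in large
$N$, by Theorem \ref{KAC}. The entropy inequality
$$
\P_v(A_N)\le\frac{\ln2+H(\P_v|\K_v)}{\ln\big(1/\K_v(A_N)\big)}
$$
shows that $\P_v(A_N)\to0$ in probability. Hence $\E\,\P_v(A_N)\to0$.
\end{proof}

\section{Final remarks and perspectives}

Theorems \ref{MAIN} and \ref{KAC} explain why the obstruction to a Markovian
kinetic equation found for the periodic Lorentz gas does not affect a gas of
many particles in a periodic box. The heavy tail of $\Phi$ is produced by
long relative flights. When $N$ is large, a third ball interrupts the flight
of a pair after a relative distance of order $R/N$. At leading order, the
only remaining effect of the lattice is that a ball which has just left its
partner can only hit the primitive periodic images of that partner. This is
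the origin of the factor $1/\zeta(d)$.

The main question left open is the joint limit. A diagonal argument gives
(\ref{Boltz}) when $N\to\infty$ slowly enough in terms of $r$. One expects
it in the whole range $1\ll N\ll R$, which would connect the present work to
\cite{DHM2}. Our proof gives no rate in Proposition \ref{JOINT}, and it
compares the initial law with the Liouville measure, at a cost which is
exponential in $N$.

A second question is the rate of approach to equilibrium of $V(t)$ for fixed
$N$. Formula (\ref{Tail}) suggests that this rate is only polynomial.

\section{Appendix:\\Background on random lattices}

The spaces
$$
X_0=SL_d(\R)/SL_d(\Z)\quad\hbox{and}\quad
X=(SL_d(\R)\ltimes\R^d)/(SL_d(\Z)\ltimes\Z^d)
$$
have unique probability measures invariant under $SL_d(\R)$ and
$SL_d(\R)\ltimes\R^d$ respectively. We have used the following facts.

\smallskip\noindent
(A1) (Marklof--Str\"ombergsson \cite[section 5]{MS1}.) Let $e\in\S^{d-1}$ be
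random with an absolutely continuous law. As $r\to0^+$, $D_r(e)\Z^d$
converges in law to the Haar measure of $X_0$. If $x\notin\Q^d$, then
$D_r(e)(\Z^d-x)$ converges in law to the Haar measure of $X$. (In \cite{MS1}
the lattices are rotated so that $e$ becomes the first basis vector. The
convergence there is joint with $e$, and Haar measures are invariant under
rotations, so that the two forms are equivalent.)

\smallskip\noindent
(A2) (Howe--Moore \cite{HM}.) In an ergodic action of $SL_d(\R)$ preserving
a probability measure, every nontrivial unipotent element is mixing. This
applies to $X_0$. It also applies to $X$, because $SL_d(\Z)$ is ergodic on
$\T^d$.

\smallskip\noindent
(A3) (Siegel \cite{Si}.) For a random $\La\in X_0$, the expected number of
nonzero vectors in a Borel set $B$ is $|B|$. The expected number of
primitive vectors in $B$ is $|B|/\zeta(d)$. By averaging over translations,
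the points of a random $\La\in X$ have intensity $dy$, and its ordered pairs
of distinct points have intensity $dy\,dy'$.

\smallskip\noindent
(A4) (Rogers \cite{Ro}.) For $d\ge3$, the pairs of linearly independent
vectors of a random $\La\in X_0$ have intensity $dz\,dz'$. Writing $z$ as a
positive integer multiple of a primitive vector, one sees that the pairs in
which $z$ is primitive have intensity $\zeta(d)^{-1}dz\,dz'$.

\end{document}
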